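\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{latexsym,amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Affine cartesian codes achieve capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that affine cartesian codes achieve Shannon capacity on
symmetric channels, with block error probability exponentially small in
the minimum distance. The bound is uniform over all finite fields and all
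grids with sides of comparable size, and the grid need not have any
symmetry. Over a fixed field we find the exact error exponent at every
rate below capacity. We also locate the decoding threshold of an
evaluation code on an arbitrary set of projective points in terms of
generalized Hamming weights.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Fix a field $K$ and finite subsets $A_1,\ldots,A_n$ of $K$ whose sizes
$d_i=|A_i|$ satisfy $2\leq d_1\leq\cdots\leq d_n$. The {\it grid\/}
$$
X^*=A_1\times\cdots\times A_n\subset K^n
$$
has $N=d_1\cdots d_n$ points. Evaluating at these points the polynomials
of degree at most $d$ in $K[t_1,\ldots,t_n]$, one obtains the {\it affine
cartesian code\/} $C_{X^*}(d)$ of L\'opez, Renter\'\i a-M\'arquez and
Villarreal \cite{LRV}. Its {\it rate\/} is $R(d)=\dim_KC_{X^*}(d)/N$. Put
$r=\sum_{i=1}^n(d_i-1)$. By \cite[Theorem~3.8]{LRV}, its {\it minimum
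distance\/} for $1\leq d<r$ is
\begin{equation}\label{lrv}
\delta_{X^*}(d)=(d_{k+1}-\ell)d_{k+2}\cdots d_n,
\end{equation}
where $d=\sum_{i=1}^k(d_i-1)+\ell$ and $1\leq\ell\leq d_{k+1}-1$. This
formula tells how many errors the code corrects in the worst case. Here we
determine how much random noise it corrects, and how reliably.

Let $K=\F_q$. A {\it channel\/} $W$ is a family $(W_a)_{a\in K}$ of
probability distributions on a finite set or, more generally, on a
standard Borel space $\Omega$. When a word $(c_x)$ is sent, the receiver
sees independent symbols $Y_x$ with laws $W_{c_x}$. We call $W$ {\it
symmetric\/} if for each affine permutation $\sigma$ of $K$ there is a
measurable bijection of $\Omega$ that carries $W_a$ to $W_{\sigma(a)}$ for
all $a$. If this is required only for translations, we call $W$ {\it
translation symmetric}. The $q$-ary symmetric channel, the erasure
channel, their combinations, and all binary memoryless symmetric channels
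are symmetric. The {\it capacity\/} of a translation symmetric channel is
$$
\capa(W)=I(U;Y)/\ln q,
$$
where $U$ is uniform on $K$, $Y$ is the output, and $I$ is the mutual
information. The {\it block error probability\/} $P_e(C,W)$ of a code $C$
is the least probability, over all decoders, of failing to recover a
uniformly chosen word of $C$. By Shannon's converse, it cannot tend to
zero if the rate exceeds $\capa(W)$ by a fixed amount.

Our main theorem says that cartesian codes reach this limit. For all
$\varepsilon>0$ and $L\geq1$ there is $\gamma=\gamma(\varepsilon,L)>0$
such that
\begin{equation}\label{main-intro}
P_e(C_{X^*}(d),W)\leq 2e^{-\gamma\,\delta_{X^*}(d)}
\quad\mbox{ whenever }\quad R(d)\leq\capa(W)-\varepsilon,
\end{equation}
for every finite field, every grid with $d_n\leq Ld_1$, and every
symmetric channel. Under these hypotheses $\delta_{X^*}(d)\to\infty$ as
$N\to\infty$. Over a fixed field the condition on the sides holds for all
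grids, with $L=q/2$. If the channel is also fixed, we obtain the exact
exponent:
\begin{equation}\label{exp-intro}
P_e(C_{X^*}(d),W)=B(W)^{(1+o(1))\,\delta_{X^*}(d)},
\end{equation}
where $B(W)=\int\sqrt{dW_0\,dW_1}$ is the {\it Bhattacharyya parameter}.
Thus the formula (\ref{lrv}) governs the error probability at all rates
below capacity.

Much is known when $X^*=\F_q^n$, that is, for Reed-Muller codes. Kudekar,
Kumar, Mondelli, Pfister, \c{S}a\c{s}o\u{g}lu and Urbanke \cite{KKMPSU}
proved that these codes achieve capacity on erasure channels. For binary
symmetric memoryless channels, Reeves and Pfister \cite{RP1} showed that
the bit error probability vanishes below capacity, and Abbe and Sandon
\cite{AS1} showed the same for the block error probability. For fixed
$q>2$, Reeves and Pfister \cite{RP2} treated the symbol error probability
and raised the problem of the block error probability. These works, like
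the results on other families in \cite{AS2,NK}, use a transitive group of
automorphisms of the code. A general grid provides no such group. As far
as we know, (\ref{main-intro}) is new for general grids even on the
erasure channel, and (\ref{exp-intro}) is new even for binary Reed-Muller
codes.

We replace transitivity by a numerical invariant. Let $X$ be a finite set
and let $C\subset K^X$ be a linear code. For $T\subset X$, we write $C_T$
for the subcode of words supported in $T$ and $C|_T$ for the projection of
$C$ to $K^T$. The {\it slope\/} of $C$ is
$$
\rho(C):=\max_{\emptyset\neq T\subset X}\frac{\dim_KC_T}{|T|}
=\max_j\frac{j}{\delta_j(C)},
$$
where $\delta_j(C)$ is the $j$th generalized Hamming weight. Suppose that
the slope is below capacity. Then, whatever part of the word has been
decoded, some remaining symbol can be guessed slightly better than at
random. Multiplication by polynomials of low degree turns this guess into
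an almost certain one, and the process continues. The idea of improving a
weak guess by averaging over thinly overlapping sets of coordinates is due
to Abbe and Sandon \cite{AS2}, who apply it to the bit error probability
of transitive codes. Generalized Hamming weights were used in a different
way in \cite{PSZ}, to pass from bit to block decoding of erasures.

In Section~\ref{slope-section} we show that the slope of a cartesian code
equals its rate (Proposition~\ref{slope-rate}), and that the rate varies
slowly with $d$. Section~\ref{threshold-section} deals with evaluation
codes on an arbitrary set of $N$ points of $\mathbb{P}^n(\F_q)$. We prove
that the slope is their decoding threshold, up to a shift of
$O(\ln\ln N)$ in the degree (Theorem~\ref{threshold},
Corollary~\ref{most-degrees}). It follows that cartesian codes and
projective Reed-Muller codes over a fixed field achieve capacity
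(Corollary~\ref{fixed-field}).

In Section~\ref{erasure-section} the field is arbitrary, and we find the
density at which a random subset of a grid determines the words of
$C_{X^*}(d)$ (Theorem~\ref{interpolation}). In
Section~\ref{capacity-section} we prove (\ref{main-intro})
(Theorem~\ref{main}) and show that it is false without a condition on the
sides (Example~\ref{unbalanced}). In Section~\ref{exponent-section} we
count the words of small weight and prove (\ref{exp-intro})
(Theorem~\ref{exponent}).

All our results concern optimal decoding. The decoders that occur in the
proofs are not efficient.

Our references for standard facts are \cite{CLO} (Gr\"obner bases) and
\cite{CT} (entropy $\Ent$, relative entropy $D(\cdot\|\cdot)$, and the
inequalities of Fano and Pinsker). These quantities are taken with natural
logarithms, while $h_2$ is the binary entropy function in base $2$. The
weight of a word $c$ is $\|c\|$, the minimum distance of $C$ is
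$\delta(C)$, and $p$ is the characteristic of $\F_q$.

\section{Slopes and Hilbert functions}\label{slope-section}

This section contains the algebraic facts that we need. A set $V\subset X$
is an {\it information set\/} of $C\subset K^X$ if the projection
$C\to K^V$ is bijective. In that case $\dim_KC_T\leq|V\cap T|$ for all
$T\subset X$.

\begin{lemma}\label{subgroups}
Let $C\subset\F_q^X$ be a linear code and let $H_x$, $x\in X$, be additive
subgroups of $\F_q$. Then
$\ln|C\cap\prod_xH_x|\leq\rho(C)\sum_x\ln|H_x|$.
\end{lemma}

\begin{proof}
Order $X$ so that $|H_x|$ is non-decreasing. Let $V$ consist of the points
whose coordinate function on $C$ is not a linear combination of the
earlier ones. This is an information set, and $|V\cap T|=\dim_KC_T$ for
each final segment $T$ of $X$. The sets $T_j=\{x\colon|H_x|\geq p^j\}$ are
final segments. Hence
$$
\log_p\Big|C\cap\prod_xH_x\Big|\leq\sum_{x\in V}\log_p|H_x|
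=\sum_{j\geq1}|V\cap T_j|\leq\rho(C)\sum_{j\geq1}|T_j|,
$$
and the last sum equals $\sum_x\log_p|H_x|$.
\end{proof}

A polynomial is {\it reduced\/} if its degree in $t_i$ is less than $d_i$
for all $i$. Each word of $C_{X^*}(d)$ comes from a unique reduced
polynomial, and this polynomial has degree at most $d$
\cite[Section~2]{LRV}. Therefore
\begin{equation}\label{rate}
R(d)=\Pr(\xi_1+\cdots+\xi_n\leq d),
\end{equation}
where the $\xi_i$ are independent and $\xi_i$ is uniform on
$\{0,\ldots,d_i-1\}$.

For $X^*=\F_q^n$ the next result is equivalent to an inequality of Nie and
Wang \cite{NW}, and the whole weight hierarchy of a cartesian code was
found by Beelen and Datta \cite{BD}. We give a direct proof.

\begin{proposition}\label{slope-rate}
$\rho(C_{X^*}(d))=R(d)$ for all $d\geq0$.
\end{proposition}

\begin{proof}
Enumerate $A_i=\{a_{i,0},\ldots,a_{i,d_i-1}\}$. For each $\alpha$ with
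$0\leq\alpha_i<d_i$, put
\begin{equation}\label{newton}
P_\alpha=(a_{1,\alpha_1},\ldots,a_{n,\alpha_n}),\qquad
g_\alpha=\prod_{i=1}^n\prod_{j<\alpha_i}(t_i-a_{i,j}).
\end{equation}
Then $g_\alpha$ has degree $|\alpha|=\sum_i\alpha_i$, and
$g_\alpha(P_\beta)\neq0$ if and only if $\beta_i\geq\alpha_i$ for all $i$.
By triangularity, $C_{X^*}(d)$ projects onto $K^V$, where
$V=\{P_\alpha\colon|\alpha|\leq d\}$. As $|V|=R(d)N$, this is an
information set. Now choose the enumerations independently and uniformly
at random. By (\ref{rate}), each point lies in $V$ with probability
$R(d)$. Thus $\dim_KC_{X^*}(d)_T\leq\E|V\cap T|=R(d)|T|$, with equality
for $T=X^*$.
\end{proof}

\begin{lemma}\label{increments}
$R(d+1)-R(d)\leq7/(d_1\sqrt n)$ for all $d\geq0$.
\end{lemma}

\begin{proof}
This is clear for $n=1$, so let $n\geq2$. For an integer $a\geq2$ and
$|u|\leq1/2$, put $\psi_a(u)=\E\,e^{2\pi i\xi u}$, where $\xi$ is uniform
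on $\{0,\ldots,a-1\}$. We claim that
$|\psi_a(u)|^2\leq(1+a^2u^2/2)^{-1}$. If $a|u|\geq3/5$, this follows from
$|\psi_a(u)|\leq1/(2a|u|)$. If $a|u|\leq3/5$, let $\xi'$ be an independent
copy of $\xi$. Since $|\sin\pi v|\geq3|v|/2$ for $|v|\leq3/5$, we get
$$
1-|\psi_a(u)|^2=2\,\E\sin^2(\pi(\xi-\xi')u)\geq
\frac92\,u^2\,\frac{a^2-1}{6}\geq\frac{a^2u^2}{2},
$$
and the claim follows. By (\ref{rate}), Fourier inversion and Bernoulli's
inequality,
\[
R(d+1)-R(d)\leq\int_{-1/2}^{1/2}\prod_{i=1}^n|\psi_{d_i}(u)|\,du
\leq\int_{-\infty}^{\infty}\frac{du}{1+nd_1^2u^2/4}
=\frac{2\pi}{d_1\sqrt n}.\qedhere
\]
\end{proof}

\begin{lemma}\label{small-sets}
Let $a\geq d_n$ and $s\geq0$ be integers.

{\rm(a)} If $J\subset X^*$ and $|J|\leq a^{s/(a-1)}$, then every function
$J\to K$ is given by a polynomial of degree at most $s$.

{\rm(b)} If $0\leq d\leq r$, then
$\delta_{X^*}(d)\geq\max\{r-d+1,\ a^{(r-d)/(a-1)}\}$.

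{\rm(c)} If $R(d)\leq1-\varepsilon$ with $\varepsilon>0$, then
$r-d\geq\varepsilon d_1\sqrt n/7$.
\end{lemma}

\begin{proof}
By convexity, $j+1\geq a^{j/(a-1)}$ for $0\leq j\leq a-1$.

(a) The standard monomials of the vanishing ideal of $J$, for any monomial
order, give a basis of $K^J$. They are reduced, and a divisor of a
standard monomial is standard. So each standard monomial $t^\alpha$
satisfies $|J|\geq\prod_i(\alpha_i+1)\geq a^{|\alpha|/(a-1)}$, whence
$|\alpha|\leq s$.

(b) By (\ref{lrv}), $\delta_{X^*}(d)$ is a product of integers
$e_j\in[1,a]$ with $\sum_j(e_j-1)=r-d$. The same is true for $d=0$ and
$d=r$. Both bounds follow.

(c) This follows from Lemma~\ref{increments}, because $R(r)=1$.
\end{proof}

\section{The threshold of an evaluation code}\label{threshold-section}

In this section $K=\F_q$ and $W$ is a translation symmetric channel. We
first recall a concentration inequality. It is a form of the tail bound
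for read-$k$ families of Gavinsky, Lovett, Saks and Srinivasan
\cite{GLSS}.

\begin{lemma}\label{read-k}
Let $Z_y$, $y\in X$, be independent random variables. Let
$(m_G)_{G\subset X}$ be a probability vector with
$\sum_{G\ni y}m_G\leq\eta$ for all $y$. For each $G$, let $F_G$ be a
function of $(Z_y)_{y\in G}$ with values in $[-1,1]$, and put
$F=\sum_Gm_GF_G$. Then $\Pr(|F-\E F|\geq t)\leq2e^{-t^2/(2\eta)}$ for all
$t>0$.
\end{lemma}

\begin{proof}
Finner's inequality \cite{Finner} states that
$\E\prod_Gf_G^{w_G}\leq\prod_G(\E f_G)^{w_G}$ if $f_G\geq0$ depends only
on $(Z_y)_{y\in G}$, $w_G\geq0$, and $\sum_{G\ni y}w_G\leq1$ for all $y$.
Take $w_G=m_G/\eta$ and $f_G=\exp(\pm t(F_G-\E F_G))$. By Hoeffding's
lemma, $\E f_G\leq e^{t^2/2}$. Hence
$\E\exp(\pm t(F-\E F)/\eta)\leq e^{t^2/(2\eta)}$, and Markov's inequality
finishes the proof.
\end{proof}

The following quantity is familiar from the theory of group codes
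\cite{CF}.

\begin{definition}
For an additive subgroup $H$ of $K$, let $I_H$ be the mutual information
between an input uniform on $H$ and the output of $W$. We set
$$
\kappa(W)=\min_{H\neq0}I_H/\ln|H|.
$$
\end{definition}

\begin{lemma}\label{kappa}
If $q$ is prime or $W$ is symmetric, then $\kappa(W)=\capa(W)$.
\end{lemma}

\begin{proof}
The first case is trivial. Let $W$ be symmetric, let $U$ be uniform on
$K$, and let $Y$ be the output. By translation symmetry,
$$
h(H):=\ln|H|-I_H=\Ent(U\mid Y)-\Ent(U+H\mid Y).
$$
The cosets $U+H$ and $U+H'$ together determine $U+(H\cap H')$, and each of
them determines $U+(H+H')$. So the submodularity of entropy gives
$$
h(H)+h(H')\leq h(H\cap H')+h(H+H').
$$
Let $\theta=1-\kappa(W)$. Then $h(H)\leq\theta\ln|H|$ for all $H$, with
equality for some $H\neq0$. By the last display, the subgroups for which
equality holds are closed under sums. By symmetry, they are also closed
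under multiplication by non-zero scalars. Hence $K$ is one of them.
\end{proof}

\begin{proposition}\label{peeling}
Let $C\subset K^X$ be a linear code of length $N$ and let
$\varepsilon,\eta>0$. Let $G$ be a random subset of $X$ with
$\Pr(x\in G)=\eta$ and $\Pr(x,y\in G)\leq\eta^2$ for all $x\neq y$. If
$\rho(C|_G)\leq\kappa(W)-\varepsilon$ whenever $G\neq\emptyset$, then
$$
P_e(C,W)\leq4qN\exp\big(-\varepsilon^2/(q^4\eta)\big).
$$
\end{proposition}

\begin{proof}
Put $\kappa=\kappa(W)$ and $b=4\exp(-\varepsilon^2/(q^4\eta))$. For
additive subgroups $H_x$ of $K$, consider the group
$\Gamma=C\cap\prod_xH_x$. We prove that
\begin{equation}\label{induction}
P_e(\Gamma,W)\leq b\sum_x\log_p|H_x|
\end{equation}
by induction on the sum. The proposition follows by taking $H_x=K$ for all
$x$. We may assume that $\Gamma\neq0$. After shrinking the $H_x$, we may
also assume that $\Gamma$ projects onto each of them. Let $U$ be uniform
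on $\Gamma$ and let $Y$ be the received word. Then $U_x$ is uniform on
$H_x$.

\underline{Step (I)}: We find a symbol that can be guessed. Fix $G$ and an
order on it, and let $Y_{<x}$ denote the outputs at the points of $G$ that
precede $x$. Given $U_x$, the output $Y_x$ is independent of $U$ and of
the other outputs. So the chain rule and the data processing inequality
give
$$
I(U;Y_G)=\sum_{x\in G}\big(I(U_x;Y_x)-I(Y_x;Y_{<x})\big)
\geq\sum_{x\in G}\big(\kappa\ln|H_x|-I(U_x;Y_{G\setminus x})\big).
$$
On the other hand, Lemma~\ref{subgroups} applied to $C|_G$ gives
$$
I(U;Y_G)\leq\Ent(U_G)\leq(\kappa-\varepsilon)\sum_{x\in G}\ln|H_x|.
$$
Thus $\sum_{x\in G}I(U_x;Y_{G\setminus x})\geq
\varepsilon\sum_{x\in G}\ln|H_x|$. The points with $H_x=0$ contribute to
neither side. Averaging over $G$, we find a point $x$ with $H_x\neq0$ and
\begin{equation}\label{weak}
\sum_Gm_G\,I(U_x;Y_{G\setminus x})\geq\varepsilon\ln|H_x|,
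\end{equation}
where $(m_G)$ is the law of $G$ conditioned on $x\in G$. We fix this
point.

For a character $\chi$ of $H_x$, put
$F_{G,\chi}=\E[\chi(U_x)\mid Y_{G\setminus x}]$. By $\ln z\leq z-1$ and
Parseval's identity, the relative entropy of a distribution $\mu$ on $H_x$
with respect to the uniform one is at most
$$
|H_x|\sum_a\mu(a)^2-1=\sum_{\chi\neq1}\Big|\sum_a\mu(a)\chi(a)\Big|^2.
$$
Applying this to the conditional law of $U_x$, we get
$I(U_x;Y_{G\setminus x})\leq\sum_{\chi\neq1}\E|F_{G,\chi}|^2$. By
(\ref{weak}), there is $\chi\neq1$ such that
$$
m:=\sum_Gm_G\,\E|F_{G,\chi}|^2\geq
\frac{\varepsilon\ln|H_x|}{|H_x|-1}\geq\frac{\varepsilon}{q}.
$$

\underline{Step (II)}: We recover $\chi(U_x)$. For $u\in\Gamma$,
translation symmetry gives a coordinatewise bijection $\tau_u$ of
$\Omega^X$ such that $(U+u,\tau_uY)$ has the same law as $(U,Y)$. Hence
$F_{G,\chi}(\tau_uY)=\chi(u_x)F_{G,\chi}(Y)$ almost surely. It follows
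that $\overline{\chi(u_x)}\,\E[F_{G,\chi}\mid U=u]$ does not depend on
$u$. So it equals its average, which is
$\E[\overline{\chi(U_x)}F_{G,\chi}]=\E|F_{G,\chi}|^2$. Therefore the
function $F=\sum_Gm_GF_{G,\chi}$ of the received word satisfies
$$
\E[F\mid U=u]=m\chi(u_x)\quad\mbox{ for all }u\in\Gamma.
$$

We estimate $\chi(U_x)$ by the $p$th root of unity nearest to $F/m$.
Distinct $p$th roots of unity are at distance at least $4/p$. So the
estimate is wrong only if the real or the imaginary part of
$F-m\chi(U_x)$ has absolute value at least $\sqrt2\,m/p$. Given $U=u$, the
outputs are independent. The function $F_{G,\chi}$ does not involve $Y_x$,
and $\sum_{G\ni y}m_G\leq\eta$ for $y\neq x$. By Lemma~\ref{read-k}, the
estimate is wrong with probability at most
$4\exp(-m^2/(p^2\eta))\leq b$.

\underline{Step (III)}: Let $\Gamma'$ be the group obtained when $H_x$ is
replaced by $\ker\chi$, which has index $p$. Given $\chi(U_x)$, the word
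$U$ is uniform on a known coset of $\Gamma'$. By translation symmetry,
this coset has the same error probability as $\Gamma'$. Hence
$P_e(\Gamma,W)\leq b+P_e(\Gamma',W)$, which proves (\ref{induction}).
\end{proof}

Now let $X$ be any set of $N$ points of $\mathbb{P}^n(\F_q)$, each with a
fixed representative in $K^{n+1}$. Let $C_X(d)$ be the code obtained by
evaluating the forms of degree $d$, and put $\rho_X(d)=\rho(C_X(d))$. The
representatives $(x,1)$, $x\in X^*$, give the cartesian codes.

\begin{theorem}\label{threshold}
Let $W$ be translation symmetric, let $\varepsilon>0$, and let $d,s\geq0$
be integers.

{\rm(a)} If $\rho_X(d+s)\leq\kappa(W)-\varepsilon$, then
$P_e(C_X(d),W)\leq4qN\exp(-\varepsilon^2q^{-4}e^{s/q})$.

{\rm(b)} If $\rho_X(d)\geq\capa(W)+\varepsilon$, then
$P_e(C_X(d),W)\geq\varepsilon^2/9$.
\end{theorem}

\begin{proof}
(a) Let $g$ be a product of $s$ independent uniformly random linear forms,
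and let $G=\{x\in X\colon g(x)\neq0\}$. The values of a random linear form
at two distinct projective points are independent and uniform. Hence
$\Pr(x\in G)=\eta$ and $\Pr(x,y\in G)=\eta^2$ for $x\neq y$, where
$\eta=(1-1/q)^s\leq e^{-s/q}$. The map $c|_G\mapsto gc$ is a linear
injection of $C_X(d)|_G$ into $C_X(d+s)$ that preserves supports. So
$\rho(C_X(d)|_G)\leq\rho_X(d+s)$, and Proposition~\ref{peeling} applies.

(b) Put $C=C_X(d)$ and choose $T\neq\emptyset$ with
$\dim_KC_T=\rho(C)|T|$. Revealing the coset of the sent word modulo $C_T$
can only help the receiver, so $P_e(C,W)\geq P:=P_e(C_T,W)$. If $U$ is
uniform on $C_T$, then $\Ent(U\mid Y)\geq\varepsilon|T|\ln q$. Fano's
inequality now gives $\varepsilon\leq h_2(P)+P\leq3\sqrt P$.
\end{proof}

\begin{corollary}\label{most-degrees}
Fix $q$ and $\varepsilon>0$. For every set $X$ of $N\geq3$ points in a
projective space over $\F_q$, all but $O(\ln\ln N)$ degrees $d$ have the
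following property. For every symmetric channel $W$,
$$
\begin{array}{ll}
P_e(C_X(d),W)\leq1/N&\mbox{ if }\ \capa(W)\geq\rho_X(d)+\varepsilon,\\
P_e(C_X(d),W)\geq\varepsilon^2/9&\mbox{ if }\ \capa(W)\leq\rho_X(d)-\varepsilon.
\end{array}
$$
\end{corollary}

\begin{proof}
Slopes do not change under extension of scalars, and over a large field
some linear form has no zero on $X$. Multiplying by this form, we see that
$\rho_X$ is non-decreasing. Let $s\geq0$ be the least integer with
$(\varepsilon/2)^2q^{-4}e^{s/q}\geq\ln(4qN^2)$, so that $s=O(\ln\ln N)$.
As $\sum_d(\rho_X(d+s)-\rho_X(d))\leq s$, at most $2s/\varepsilon$ degrees
satisfy $\rho_X(d+s)>\rho_X(d)+\varepsilon/2$. For the other degrees,
apply Theorem~\ref{threshold} and Lemma~\ref{kappa}.
\end{proof}

\begin{corollary}\label{fixed-field}
For all $q$ and $\varepsilon>0$ there is $n_0$ with the following
property. Let $n\geq n_0$, and let $C$ be a cartesian code on a grid in
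$\F_q^n$, or a projective Reed-Muller code $C_X(d)$ with
$X=\mathbb{P}^n(\F_q)$ and $d\geq1$. If $W$ is translation symmetric and
$C$ has length $N$ and rate at most $\kappa(W)-\varepsilon$, then
$P_e(C,W)\leq1/N$.
\end{corollary}

\begin{proof}
We claim that in both families the slope equals the rate, and that the
rate grows by $O(1/\sqrt n)$ when $d$ grows by one. For cartesian codes
this was shown in Section~\ref{slope-section}. In the projective case,
${\rm GL}_{n+1}(K)$ permutes the information sets and is transitive on the
points. A random translate of an information set thus shows, as in
Proposition~\ref{slope-rate}, that the slope is the rate. Restriction to a
coordinate hyperplane maps $C_X(d)$ onto the corresponding code on
$\mathbb{P}^{n-1}$, with kernel isomorphic to $C_{K^n}(d-1)$. Hence
$\dim_KC_X(d)=1+\sum_{j=1}^n\dim_KC_{K^j}(d-1)$. By
Lemma~\ref{increments}, this grows by at most
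$\sum_{j=1}^n7q^{j-1}/\sqrt j=O(N/\sqrt n)$, which proves the claim.

Take $s=\lceil2q\ln n\rceil$. For large $n$ we have
$\rho_X(d+s)\leq\kappa(W)-\varepsilon/2$. Theorem~\ref{threshold} gives
$P_e(C,W)\leq4qN\exp(-\varepsilon^2n^2/(4q^4))$. Since $N\leq q^{n+1}$,
this is at most $1/N$ for large $n$.
\end{proof}

\begin{remark}
In general $\kappa(W)$ cannot be replaced here by a larger number. For
$X^*=\{0,1\}^n$, the words with all entries in a subgroup $H$ form a group
of order $|H|^{R(d)N}$. So the proof of Theorem~\ref{threshold}(b) shows
that $P_e\geq\varepsilon^2/9$ when $R(d)\geq\kappa(W)+\varepsilon$.
\end{remark}

\section{Random interpolation on grids}\label{erasure-section}

The random multipliers of the previous section have too high a degree when
the field is large. For erasures we now give another argument, valid over
an arbitrary field $K$. A {\it random set of density\/} $\theta$ contains
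each point of $X$ independently with probability $\theta$. For such a set
$E$ and a linear code $C\subset K^X$, we put
$$
\phi_C(\theta)=\E\dim_KC_E.
$$
This function is non-decreasing. It bounds the probability that a word is
not determined by its entries outside $E$. The next lemma is a variant of
Marton's coupling argument \cite{Marton}.

\begin{lemma}\label{coupling}
Let $\varepsilon>0$ and $0\leq\theta\leq1-\varepsilon$. Let
$\widetilde E$ be a random set of density $\theta$ conditioned on an event
of probability $u>0$. Then $\widetilde E$ can be coupled with a random set
$E'$ of density $\theta+\varepsilon$ so that
$\E|\widetilde E\setminus E'|\leq\ln(1/u)/(8\varepsilon)$.
\end{lemma}

\begin{proof}
We may assume that $\theta>0$. Order $X$, and let $\theta_x$ be the
conditional probability that $x\in\widetilde E$, given the earlier points
of $\widetilde E$. Take independent uniform variables $v_x\in[0,1]$. Put
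$x$ in $\widetilde E$ if $v_x<\theta_x$, and put $x$ in $E'$ if
$v_x<\theta+\varepsilon$. By the inequality
$(z-\varepsilon)_+\leq z^2/(4\varepsilon)$ and Pinsker's inequality,
$$
\E|\widetilde E\setminus E'|=\sum_x\E(\theta_x-\theta-\varepsilon)_+
\leq\frac1{8\varepsilon}\sum_x\E\,
D\big({\rm Ber}(\theta_x)\,\|\,{\rm Ber}(\theta)\big).
$$
By the chain rule, the last sum is the relative entropy of the conditioned
law with respect to the unconditioned one. This is $\ln(1/u)$.
\end{proof}

\begin{proposition}\label{erasure-peeling}
Let $C=C_{X^*}(d)$, let $s\geq0$ be an integer, and let
$m=\lfloor d_n^{\,s/(d_n-1)}\rfloor$. If $\varepsilon>0$ and
$0\leq\theta\leq1-R(d+s)-2\varepsilon$, then
$\phi_C(\theta)\leq Ne^{-8\varepsilon^2m}$.
\end{proposition}

\begin{proof}
Put $C'=C_{X^*}(d+s)$ and $\rho=R(d+s)$. Let $E$ and $E'$ be random sets
of densities $\theta$ and $\theta+\varepsilon$. For
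$x\in T\subset X^*$, let $\mathcal A(T,x)$ be the event that some word of
$C_{E\cap T}$ is non-zero at $x$. We claim that every non-empty $T$ has a
point $x$ with $\Pr\mathcal A(T,x)\leq e^{-8\varepsilon^2m}$.

Call $x\in T$ {\it hidden\/} if some $c'\in C'$ satisfies
$x\in\supp c'\subset(E'\cap T)\cup\{x\}$. This event is independent of the
event $x\in E'$. The words $c'$ attached to the hidden points of
$T\setminus E'$ are linearly independent and lie in $C'_T$. Taking
expectations and using Proposition~\ref{slope-rate}, we get
$$
(1-\theta-\varepsilon)\sum_{x\in T}\Pr(x\mbox{ is hidden})\leq\rho|T|.
$$
So some $x\in T$ is hidden with probability at most
$\rho/(\rho+\varepsilon)\leq1-\varepsilon$.

Assume that $u=\Pr\mathcal A(T,x)$ is positive, and apply
Lemma~\ref{coupling} to this event. There is always a word $c\in C$ with
$x\in\supp c\subset\widetilde E\cap T$. If $|\widetilde E\setminus E'|<m$,
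Lemma~\ref{small-sets}(a) gives a polynomial $g$ of degree at most $s$
that is non-zero at $x$ and vanishes at all other points of
$\widetilde E\setminus E'$. Then the word $gc\in C'$ shows that $x$ is
hidden. Therefore
$$
\varepsilon\leq\Pr(|\widetilde E\setminus E'|\geq m)
\leq\ln(1/u)/(8\varepsilon m),
$$
which proves the claim.

Start with $T_1=X^*$, choose $x_j\in T_j$ as in the claim, and set
$T_{j+1}=T_j\setminus\{x_j\}$. The difference
$\dim_KC_{E\cap T_j}-\dim_KC_{E\cap T_{j+1}}$ is the indicator of
$\mathcal A(T_j,x_j)$. Summing over $j=1,\ldots,N$ gives the result.
\end{proof}

\begin{lemma}\label{erasure-decay}
Let $C\neq0$ be a linear code, let $\varepsilon>0$ and let
$0\leq\theta\leq1-2\varepsilon$. If $\phi_C(\theta+2\varepsilon)\leq1$,
then $\phi_C(\theta)\leq\varepsilon^{-1}e^{-\varepsilon^2\delta(C)}$.
\end{lemma}

\begin{proof}
Put $\delta=\delta(C)$. Let $E$ have density $\theta+\varepsilon$ and let
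$k=\dim_KC_E$. Apply Lemma~\ref{coupling} to the event $k\geq j$. Since
$\dim_KC_{E'}\geq j-|\widetilde E\setminus E'|$ and
$\E\dim_KC_{E'}\leq1$, we obtain
$\Pr(k\geq j)\leq e^{-8\varepsilon(j-1)}$ for $j\geq1$.

To get a set of density $\theta$, delete each point of $E$ according to a
coin with success probability
$\varepsilon/(\theta+\varepsilon)\geq\varepsilon$. We make the first
$\delta$ tosses as follows. If the current set supports a non-zero word,
that word has a point in its support whose coin has not been tossed, and
we toss that coin. A success lowers the dimension by one. If the current
set supports no such word, we toss a dummy coin. The number $b$ of
successes is binomial and independent of $E$, and the final dimension is
at most $(k-b)_+$. Hence
$$
\phi_C(\theta)\leq\sum_{j\geq1}\Pr(k\geq j+b)\leq
\frac{\E\,e^{-8\varepsilon b}}{1-e^{-8\varepsilon}}\leq
\frac{(1-\varepsilon(1-e^{-8\varepsilon}))^\delta}{1-e^{-8\varepsilon}}.
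$$
Finally, $1-e^{-8\varepsilon}\geq\varepsilon$ because
$\varepsilon\leq1/2$.
\end{proof}

\begin{theorem}\label{interpolation}
For all $\varepsilon>0$ and $L\geq1$ there is $N_0$ with the following
property. Let $X^*$ be a grid over any field, with $d_n\leq Ld_1$ and
$N\geq N_0$, and let $C=C_{X^*}(d)$. If
$0\leq\theta\leq1-R(d)-\varepsilon$, then
$$
\phi_C(\theta)\leq5\varepsilon^{-1}
\exp\big(-\varepsilon^2\delta_{X^*}(d)/25\big).
$$
\end{theorem}

\begin{proof}
Put $\beta=\varepsilon/5$ and $s=\lfloor\beta d_1\sqrt n/7\rfloor$. By
Lemma~\ref{increments}, $R(d+s)\leq R(d)+\beta$, and so
$\theta+2\beta\leq1-R(d+s)-2\beta$. Proposition~\ref{erasure-peeling}
gives $\phi_C(\theta+2\beta)\leq Ne^{-8\beta^2m}$, with $m$ as defined
there.

Let $z=\sqrt n\,\ln d_n$. We have $\ln N\leq n\ln d_n\leq2z^2$ and
$N\leq(Ld_1)^n$. So both $z$ and $d_1\sqrt n$ tend to infinity with $N$.
For large $N$ we thus have $s/(d_n-1)\geq\beta\sqrt n/(8L)$, and hence
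$m\geq\lfloor e^{\beta z/(8L)}\rfloor$. Therefore
$\phi_C(\theta+2\beta)\leq\exp(2z^2-8\beta^2m)\leq1$ for large $N$, and
Lemma~\ref{erasure-decay} applies.
\end{proof}

Thus, with high probability, a polynomial of degree at most $d$ that
vanishes on a random set of density $R(d)+\varepsilon$ vanishes on the
whole grid. No set of fewer than $R(d)N$ points has this property.

\section{Cartesian codes on symmetric channels}\label{capacity-section}

We return to $K=\F_q$ and prove (\ref{main-intro}), treating large and
small fields separately. For a channel $W$, let $\pi_a$ be the density of
$W_a$ with respect to $\sum_bW_b$. Then $\pi_a(y)$ is the probability that
a uniform input equals $a$, given the output $y$.

For large fields we compare $W$ with an erasure channel. The tool is an
inequality of Samorodnitsky \cite{Sam}, which was applied to such
comparisons in \cite{HSS} and extended to all finite fields in \cite{AHO}.
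We prove the version that we use.

\begin{lemma}\label{samorodnitsky}
Let $C\subset\F_q^X$ be a linear code, let $\lambda_x\in[0,1]$, and put
$z_x=(q^{\lambda_x}-1)/(q-1)$. If $E$ contains each $x$ independently with
probability $\lambda_x$, then
$$
\log_q\sum_{c\in C}\ \prod_{x\in\supp c}z_x\leq\E\dim_KC_E.
$$
\end{lemma}

\begin{proof}
The sum equals $\E|C_{E'}|$, where $E'$ contains each $x$ independently
with probability $z_x$. Adding a point to $E'$ multiplies $|C_{E'}|$ by
$1$ or $q$. So, as a function of a single $\lambda_x$, the sum has the
form
$$
(1-z_x)P+z_xQ=\frac{qP-Q}{q-1}+\frac{Q-P}{q-1}\,q^{\lambda_x},
\qquad 1\leq P\leq Q\leq qP.
$$
Its logarithm is therefore convex in each $\lambda_x$. The right-hand side
of the required inequality is affine in each $\lambda_x$, and the two
sides agree on $\{0,1\}^X$.
\end{proof}

\begin{lemma}\label{large-field}
Let $0<\beta\leq1/4$ and $q^\beta\geq8/\beta^2$. If $W$ is symmetric with
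$\capa(W)\geq4\beta$, then every linear code $C\neq0$ over $\F_q$
satisfies
$$
P_e(C,W)\leq e^{-\beta^2\delta(C)/4}
+\beta^{-1}\phi_C(1-\capa(W)+4\beta).
$$
\end{lemma}

\begin{proof}
Put $\mu_a=\pi_a+q^{\beta-1}$. We decode by maximizing
$\prod_x\mu_{c_x}(Y_x)$ over $c\in C$, and we count ties as errors. By
symmetry, we may assume that the zero word is sent. Put
$Q_x(a)=\mu_a(Y_x)/\mu_0(Y_x)$. An error occurs only if
$\prod_{x\in\supp c}Q_x(c_x)\geq1$ for some $c\neq0$.

Let $\ell_x=-\log_q\pi_0(Y_x)\geq0$, so that $\E\ell_x=1-\capa(W)$. By the
symmetry under scalars, $\E[\pi_a(Y_x)\mid\ell_x]$ is the same for all
$a\neq0$. So it is at most $1/(q-1)\leq2/q$. Hence, for $a\neq0$,
\begin{equation}\label{ratio}
\E[Q_x(a)\mid\ell_x]\leq
\frac{2/q+q^{\beta-1}}{q^{-\ell_x}+q^{\beta-1}}
\leq\min\{1+2q^{-\beta},\ 2q^{\ell_x+\beta-1}\}.
\end{equation}
Call $x$ {\it good\/} if $\ell_x+3\beta\leq1$. Since
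$\E(\ell_x+3\beta)\leq1-\beta$, this happens with probability at least
$\beta$. Mark each good point independently with probability $1-\beta$.
Set $\lambda_x=\ell_x+3\beta$ if $x$ is marked, and $\lambda_x=1$
otherwise. Then $\E\lambda_x\leq1-\capa(W)+4\beta$. Let $\mathcal F$
record the marked points and the numbers $\lambda_x$. Given $\mathcal F$,
the outputs $Y_x$ are still independent. Define $z_x$ and $E$ as in
Lemma~\ref{samorodnitsky}.

If $x$ is marked, then $z_x\geq q^{\lambda_x-1}/2$, and (\ref{ratio})
gives
$$
\E[Q_x(a)\mid\mathcal F]\leq4q^{-2\beta}z_x
\leq(1-\beta^2/4)\,q^{-\beta}z_x.
$$
A point is good and unmarked with probability at least $\beta^2$, and at a
good point the bound (\ref{ratio}) is at most $1/2$. Thus
$$
\E\big[(Q_x(a)-1)\mathbf 1_{\{x\text{ unmarked}\}}\big]
\leq2q^{-\beta}-\beta^2/2\leq-\beta^2/4.
$$
So, if $x$ is unmarked, then $z_x=1$ and
$\E[Q_x(a)\mid\mathcal F]\leq(1-\beta^2/4)z_x$.

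Let $\Phi=\E[\dim_KC_E\mid\mathcal F]$, and suppose that $\Phi\leq\beta$.
As $E$ contains all unmarked points and $\beta<1$, every non-zero word has
a marked point in its support. By Markov's inequality and
Lemma~\ref{samorodnitsky}, the conditional error probability is at most
$$
\sum_{c\neq0}\ \prod_{x\in\supp c}\E[Q_x(c_x)\mid\mathcal F]
\leq(1-\beta^2/4)^{\delta(C)}q^{-\beta}q^{\Phi}
\leq e^{-\beta^2\delta(C)/4}.
$$
Without conditioning, $E$ is a random set of density $\E\lambda_x$. Hence
$\Pr(\Phi>\beta)\leq\beta^{-1}\phi_C(1-\capa(W)+4\beta)$.
\end{proof}

For small fields we strengthen Corollary~\ref{fixed-field}. The principle
that the error probability decays exponentially in the minimum distance
below the decoding threshold goes back to Tillich and Z\'emor \cite{TZ};
see \cite{PSW} for the $q$-ary symmetric channel. We need a version for
all symmetric channels that also controls the distance to the sent word.
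We use Talagrand's inequality in the following form.

\begin{theorem}{\rm\cite[Theorem~4.1.1]{Tal}}\label{talagrand}
Let $\mathcal A,\mathcal B$ be events in a product probability space
$\Omega^X$ and let $t\geq0$. Suppose that for each $y\in\mathcal B$ there
is a non-empty $T\subset X$ such that every $y'\in\mathcal A$ differs from
$y$ in at least $t\sqrt{|T|}$ coordinates of $T$. Then
$\Pr(\mathcal A)\Pr(\mathcal B)\leq e^{-t^2/4}$.
\end{theorem}

\begin{proposition}\label{far-words}
For all $q$ and $\varepsilon>0$ there are $n_1$ and $\gamma_0>0$ with the
following property. Let $X^*\subset\F_q^n$ be a grid with $n\geq n_1$, let
$W$ be symmetric, and let $R(d)\leq\capa(W)-\varepsilon$. Then
$C_{X^*}(d)$ has a decoder that, for every $w\geq1$, returns a word at
distance at least $w$ from the sent word with probability at most
$2e^{-\gamma_0w}$.
\end{proposition}

\begin{proof}
Put $C=C_{X^*}(d)$ and $\delta=\delta(C)$. Fix $\theta>0$ with
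$\theta+h_2(\theta)\leq\varepsilon/2$. Let $\overline W=q^{-1}\sum_bW_b$
and $W'_a=(1-\theta)W_a+\theta\overline W$. The channel $W'$ is symmetric.
Telling the receiver which of the two components was used adds at most
$h_2(\theta)\ln2$ to the mutual information. Hence
$$
\capa(W')\geq(1-\theta)\capa(W)-h_2(\theta)\geq R(d)+\varepsilon/2.
$$
By Corollary~\ref{fixed-field} and Lemma~\ref{kappa}, $P_e(C,W')\leq1/4$
for large $n$.

The log-likelihood ratios of $W'$ are
$$
l_a=\ln\frac{(1-\theta)\pi_a+\theta/q}{(1-\theta)\pi_0+\theta/q},
\qquad\Lambda(c,y)=\sum_{x\in\supp c}l_{c_x}(y_x).
$$
They satisfy $|l_a|\leq M:=\ln(q/\theta)$. On the channel $W$ we decode by
maximizing $\Lambda(c,Y)$ over $c\in C$, breaking ties at random. By
symmetry, we may assume that the zero word is sent.

Let $a\neq0$. By symmetry, $\Delta=-\int l_a\,dW'_0=D(W'_0\|W'_a)$ does
not depend on $a$. By convexity,
$\Delta\geq D(W'_0\|\overline W)=\capa(W')\ln q\geq\varepsilon/3$.
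Translation symmetry gives $\int l_a\,d\overline W=0$, and so
$\int l_a\,dW_0=-\Delta/(1-\theta)$. Write
$$
W'_0=(1-\theta')W_0+\theta'\nu,\qquad
\theta'=\frac{\theta(q-1)}q,\qquad\nu=\frac1{q-1}\sum_{b\neq0}W_b.
$$
Then $\theta'\int l_a\,d\nu=\theta\Delta/(q(1-\theta))\geq2\beta$, where
$\beta=\theta\varepsilon/(6q)$.

Let $\mathcal A$ be the set of $y$ with $\Lambda(c,y)\leq-\beta\|c\|$ for
all $c\in C$. We claim that $\Pr(Y\in\mathcal A)\geq1/2$. Replace each
$Y_x$, independently with probability $\theta'$, by a sample from $\nu$.
The result $Y'$ is an output of $W'$. Suppose that $Y=y\notin\mathcal A$,
and choose $c\neq0$ with $\Lambda(c,y)>-\beta\|c\|$. Given $Y=y$, the
variable $\Lambda(c,Y')$ has mean at least $\beta\|c\|$ and variance at
most $M^2\|c\|$. By Lemma~\ref{small-sets}(b) and (c), we have
$\delta\geq2M^2/\beta^2$ for large $n$. So Chebyshev's inequality shows
that $\Lambda(c,Y')>0$ with probability at least $1/2$. In that case
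maximum likelihood decoding on $W'$ fails. Hence
$\Pr(Y\notin\mathcal A)/2\leq P_e(C,W')\leq1/4$, as claimed.

Let $\mathcal B$ be the set of $y$ with $\Lambda(c,y)\geq0$ for some
$c\in C$ of weight at least $w$. For such $y$ and $c$, every
$y'\in\mathcal A$ differs from $y$ in at least $\beta\|c\|/(2M)$
coordinates of $\supp c$. Theorem~\ref{talagrand}, with
$t=\beta\sqrt w/(2M)$, gives
$\Pr(Y\in\mathcal B)\leq2\exp(-\beta^2w/(16M^2))$.
\end{proof}

We can now prove our main theorem.

\begin{theorem}\label{main}
For all $\varepsilon>0$ and $L\geq1$ there is $\gamma>0$ with the
following property. Let $\F_q$ be any finite field, let
$X^*\subset\F_q^n$ be any grid with $d_n\leq Ld_1$, and let $W$ be any
symmetric channel over $\F_q$. If $R(d)\leq\capa(W)-\varepsilon$, then
$$
P_e(C_{X^*}(d),W)\leq2e^{-\gamma\,\delta_{X^*}(d)}.
$$
\end{theorem}

\begin{proof}
Write $P_e=P_e(C_{X^*}(d),W)$ and $\delta=\delta_{X^*}(d)$. We may assume
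that $\varepsilon<1$. Put $\beta=\varepsilon/8$ and
$q_0=(8/\beta^2)^{1/\beta}$.

\underline{Case (I)}: $q\geq q_0$. We have $\capa(W)\geq4\beta$ and
$1-\capa(W)+4\beta\leq1-R(d)-\varepsilon/2$. If $N$ is large in terms of
$\varepsilon$ and $L$, then Lemma~\ref{large-field} and
Theorem~\ref{interpolation} give
$$
P_e\leq e^{-\beta^2\delta/4}+80\,\varepsilon^{-2}e^{-\varepsilon^2\delta/100}.
$$

\underline{Case (II)}: $q<q_0$. There are finitely many such fields, and
$N\leq q_0^n$. If $N$ is large in terms of $\varepsilon$, then
Proposition~\ref{far-words} with $w=\delta$ gives
$P_e\leq2e^{-\gamma_0\delta}$, where $\gamma_0$ depends only on
$\varepsilon$.

So there are $N_1$, $M\geq2$ and $\gamma_1>0$, depending only on
$\varepsilon$ and $L$, such that $P_e\leq Me^{-\gamma_1\delta}$ for
$N\geq N_1$. Since $\delta\leq N$, we can enlarge $M$ so that this holds
for all $N$. As $P_e\leq1$, we may raise the bound to the power
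$1/\log_2M$. This gives the theorem with $\gamma=\gamma_1/\log_2M$.
\end{proof}

\begin{corollary}\label{achieve}
Let $0<R<1$ and $\varepsilon>0$. Consider a sequence of grids over
arbitrary finite fields, with $N\to\infty$ and $d_n/d_1$ bounded. Then the
degrees can be chosen so that $R(d)\to R$. For any such choice,
$P_e(C_{X^*}(d),W)\to0$ uniformly over the symmetric channels of capacity
at least $R+\varepsilon$.
\end{corollary}

\begin{proof}
We have $d_1\sqrt n\to\infty$. The first assertion follows from
Lemma~\ref{increments}, because $R(0)=1/N$ and $R(r)=1$. By
Lemma~\ref{small-sets}(b) and (c), $\delta_{X^*}(d)\to\infty$. So the
second assertion follows from Theorem~\ref{main}.
\end{proof}

\begin{remark}
For $X^*=\F_2^n$ we recover the theorem of Abbe and Sandon \cite{AS1}. For
$X^*=\F_q^n$, Corollaries~\ref{fixed-field} and \ref{achieve} give the
block error version of \cite[Theorem~1]{RP2}. The latter corollary also
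allows $q\to\infty$, with $n$ bounded or not. Taking the $A_i$ to be
multiplicative subgroups of comparable orders, we see that the
corresponding codes on the degenerate tori of \cite[Section~4]{LRV}
achieve capacity.
\end{remark}

\begin{example}\label{unbalanced}
The condition on the sides cannot be omitted. Let $m\geq2$, let
$A\subset\F_q$ have $3m$ elements, and put $X^*=\{0,1\}^m\times A$ and
$d=2m-1$. Then $R(d)=1/2$ and $\delta_{X^*}(d)=2m+1$. Let $W$ erase each
symbol with probability $2/5$, so that $\capa(W)=3/5$.

The grid is a disjoint union of $2^m$ lines $\{x\}\times A$, and the
indicator function of each line has degree $m$. Suppose that only $m-1$
points of some line escape erasure. Multiplying its indicator by the
polynomial of degree $m-1$ in $t_{m+1}$ that vanishes at these points, we
get a non-zero word supported on the erased set. This happens
independently on each line, with probability
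$$
\binom{3m}{m-1}\Big(\frac35\Big)^{m-1}\Big(\frac25\Big)^{2m+1}
=\Big(\frac{81}{125}\Big)^{m+o(m)}.
$$
Since $81/125>1/2$, it happens on some line with probability tending to
$1$. Then at least $q\geq3m$ words are equally likely. So
$P_e(C_{X^*}(d),W)\to1$ as $m\to\infty$.
\end{example}

\section{Words of small weight and the error exponent}\label{exponent-section}

In this section $q$ and $\varepsilon>0$ are fixed, $C=C_{X^*}(d)$ and
$\delta=\delta_{X^*}(d)$. Asymptotic notation refers to $n\to\infty$,
uniformly over all grids $X^*\subset\F_q^n$ and all $d$ with
$R(d)\leq1-\varepsilon$. By Lemma~\ref{small-sets},
\begin{equation}\label{delta-large}
\delta\geq q^{\,2\varepsilon\sqrt n/(7(q-1))}.
\end{equation}

We first bound the number of words whose weight is comparable to $\delta$.
For binary Reed-Muller codes such bounds were obtained by Kaufman, Lovett
and Porat \cite{KLP}, using derivatives in arbitrary directions. These are
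not available on a grid. We use instead the {\it footprint bound\/}
\cite{GH}: a reduced polynomial with leading monomial $t^\alpha$ is
non-zero at no fewer than $\prod_i(d_i-\alpha_i)$ points of $X^*$.

\begin{lemma}\label{patches}
Fix $b\geq1$. For large $n$ there is a set $\mathcal P$ of $e^{o(\delta)}$
pairs $(T,v)$, with $T\subset X^*$, $|T|\geq\delta/2$ and
$v\in(K\setminus\{0\})^T$, such that each $c\in C$ with
$0<\|c\|\leq b\delta$ satisfies $c|_T=v$ for some $(T,v)\in\mathcal P$.
\end{lemma}

\begin{proof}
Let $f$ be the reduced polynomial of $c$, let $t^\alpha$ be its leading
monomial in a graded order, and put $e_i=d_i-\alpha_i$. By the footprint
bound, $\prod_ie_i\leq b\delta$. On the other hand, if
$1\leq e_i'\leq d_i$ and $\sum_ie_i'=\sum_ie_i$, then
$\prod_ie_i'\geq\delta$. Indeed, this product is the weight of one of the
polynomials in (\ref{newton}) of degree $|\alpha|\leq d$.

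Call $i$ {\it intermediate\/} if $1<e_i<d_i$. If $i\neq j$ are
intermediate and $e_i\leq e_j$, then replacing $(e_i,e_j)$ by
$(e_i-1,e_j+1)$ multiplies the product by at most $1-q^{-2}$. Doing this
on disjoint pairs, we see that the number of intermediate indices is
bounded in terms of $q$ and $b$. Let $J=\{i\colon e_i=1\}$, let $J'$ be
its complement, and put $r_J=\sum_{i\in J}(d_i-1)$. It follows that
$\deg f=|\alpha|\leq r_J+h$, for an integer $h$ that depends only on $q$
and $b$. Expand $f$ in the variables indexed by $J$:
$$
f=\sum_\beta t_J^\beta\,f_\beta(t_{J'}),\qquad
\deg f_\beta\leq h+r_J-|\beta|.
$$

A {\it fibre\/} is a subset of $X^*$ obtained by fixing the coordinates in
$J'$. The coefficient $f_{\alpha_J}$ has leading monomial
$t_{J'}^{\alpha_{J'}}$. By the footprint bound, it is non-zero at no fewer
than $\prod_ie_i\geq\delta$ points of $\prod_{i\in J'}A_i$. So $c$ is
non-zero on at least $\delta$ fibres. Call a fibre {\it heavy\/} if it
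contains at least $n^2$ points of $\supp c$. There are at most
$b\delta/n^2$ heavy fibres. Let $T$ be the part of $\supp c$ outside them.
Then $|T|\geq\delta/2$ for large $n$.

It remains to count the pairs $(T,c|_T)$. Put
$s=\lceil(q-1)\log_q(2n^2)\rceil$. We record the set $J$, the heavy
fibres, and the polynomials $f_\beta$ with $|\beta|>r_J-s$. Suppose that
two words have the same record. On a fibre that is not heavy, their
difference has degree at most $r_J-s$ and weight less than $2n^2$. So it
is zero there, by Lemma~\ref{small-sets}(b) applied to $\prod_{i\in J}A_i$
with $a=q$ (or trivially, if $r_J<s$). Hence the record determines
$(T,c|_T)$.

At most $(n+1)^s$ polynomials are recorded, each of degree at most $h+s$.
So the number of records is at most
$$
2^n\,(q^n+1)^{b\delta/n^2}\,q^{(n+1)^{h+2s}}.
$$
Its logarithm is $O(\delta/n)+e^{O(\ln^2n)}$, which is $o(\delta)$ by
(\ref{delta-large}).
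\end{proof}

\begin{proposition}\label{count}
For fixed $b\geq1$, the code $C$ has $e^{o(\delta)}$ words of weight at
most $b\delta$.
\end{proposition}

\begin{proof}
Take $\mathcal P$ as in Lemma~\ref{patches}, with $2b$ in place of $b$. We
may assume that it is closed under $(T,v)\mapsto(T,-v)$. For a non-empty
family $\mathcal L$ of words of weight at most $b\delta$, let
$Z(\mathcal L)$ be the set of points at which all its members take the
same non-zero value. Clearly $|Z(\mathcal L)|\leq b\delta$.

Assume that $|\mathcal L|\geq2$. For each pair of distinct members $c,c'$,
choose $T$ with $(T,(c-c')|_T)\in\mathcal P$. The set $T$ is disjoint from
$Z(\mathcal L)$ and is contained in $\supp c\cup\supp c'$. So one of the
two words, say $c$, is non-zero on at least $\delta/4$ points of $T$. Draw
an arrow from $c$ to $c'$ with label $(T,(c-c')|_T)$.

Some word receives at least $(|\mathcal L|-1)/2\geq|\mathcal L|/4$ arrows,
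and at least $|\mathcal L|/(4|\mathcal P|)$ of these have the same label
$(T,v)$. Their tails agree on $T$. So they form a non-empty subfamily
$\mathcal L'$ with
$$
|\mathcal L'|\geq|\mathcal L|/(4|\mathcal P|),\qquad
|Z(\mathcal L')|\geq|Z(\mathcal L)|+\delta/4.
$$
Repeating this step, we reach a family with one member after at most $4b$
steps. Hence $|\mathcal L|\leq(4|\mathcal P|)^{4b}=e^{o(\delta)}$.
\end{proof}

\begin{theorem}\label{exponent}
Fix $\varepsilon>0$ and a symmetric channel $W$ over $\F_q$ with $B(W)>0$.
As $n\to\infty$, uniformly over all grids $X^*\subset\F_q^n$ and all $d$
with $R(d)\leq\capa(W)-\varepsilon$,
$$
P_e(C_{X^*}(d),W)=B(W)^{(1+o(1))\,\delta_{X^*}(d)}.
$$
\end{theorem}

\begin{proof}
Put $B=B(W)$. The affine group of $K$ is doubly transitive, so every pair
$(W_a,W_{a'})$ with $a\neq a'$ is isomorphic to $(W_0,W_1)$. In particular
$B<1$, since the capacity is positive.

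For the upper bound, take $\gamma_0$ as in Proposition~\ref{far-words},
fix $b\geq1$ with $e^{-\gamma_0b}\leq B$, and put $w=b\delta$. Run the
decoder of that proposition, and then choose a most likely word among
those at distance less than $w$ from its output. There are two ways to
fail. Either the first output is at distance at least $w$ from the sent
word $U$, or some word $c\neq U$ with $\|c-U\|<2w$ is at least as likely
as $U$. For a given $c$, Markov's inequality for the square root of the
likelihood ratio bounds the probability of the latter event by
$B^{\|c-U\|}\leq B^\delta$. By Proposition~\ref{count},
$$
P_e(C,W)\leq2e^{-\gamma_0b\delta}+e^{o(\delta)}B^\delta
\leq e^{o(\delta)}B^\delta.
$$

For the lower bound, fix $c\in C$ of weight $\delta$. Reveal to the
receiver the unordered pair $\{U,U\pm c\}$, with a random sign. Its two
members are equally likely to have been sent. So $P_e(C,W)$ is at least
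the error probability of the best test between $W_0^{\otimes\delta}$ and
$W_1^{\otimes\delta}$ with equal priors. By Chernoff's theorem
\cite{Chernoff}, this probability is
$$
e^{o(\delta)}\Big(\inf_{0<s<1}\int(dW_0)^s(dW_1)^{1-s}\Big)^{\delta}.
$$
The integral is convex in $s$. It is invariant under $s\mapsto1-s$,
because $a\mapsto1-a$ is a symmetry of the channel. So the infimum is
attained at $s=1/2$ and equals $B$.
\end{proof}

\begin{example}
Let $X^*=\F_2^n$, and let $W$ flip each bit with probability
$\theta\in(0,1/2)$. If $R(d)\leq1-h_2(\theta)-\varepsilon$, the block
error probability of the Reed-Muller code of degree $d$ is
$$
\big(4\theta(1-\theta)\big)^{(1+o(1))\,2^{n-d-1}}.
$$
\end{example}

\begin{example}
Let $X^*=\{0,1,2\}^n\subset\F_5^n$, with $n$ even, and let $d=n$. Every
affine automorphism of this grid fixes its centroid $(1,\ldots,1)$, so
these automorphisms are not transitive. By (\ref{rate}) the rate tends to
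$1/2$, and by (\ref{lrv}) the minimum distance is $3^{n/2}$. Hence
$$
P_e(C_{X^*}(n),W)=B(W)^{(1+o(1))\,3^{n/2}}
$$
for every symmetric channel over $\F_5$ with $\capa(W)>1/2$ and $B(W)>0$.
\end{example}

\begin{thebibliography}{99}

\bibitem{AHO} O. Abawonse, J. H\k{a}z{\l}a and R. O'Donnell, Generalized
Samorodnitsky noisy function inequalities, with applications to
error-correcting codes, arXiv:2508.06940.

\bibitem{AS1} E. Abbe and C. Sandon, A proof that Reed-Muller codes
achieve Shannon capacity on symmetric channels, Proc. 64th IEEE Symposium
on Foundations of Computer Science (2023); arXiv:2304.02509.

\bibitem{AS2} E. Abbe and C. Sandon, Reed-Muller codes have vanishing
bit-error probability below capacity: a simple tighter proof via camellia
boosting, arXiv:2312.04329.

\bibitem{BD} P. Beelen and M. Datta, Generalized Hamming weights of affine
Cartesian codes, Finite Fields Appl. {\bf 51} (2018), 130--145.

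\bibitem{Chernoff} H. Chernoff, A measure of asymptotic efficiency for
tests of a hypothesis based on the sum of observations, Ann. Math.
Statist. {\bf 23} (1952), 493--507.

\bibitem{CF} G. Como and F. Fagnani, The capacity of finite Abelian group
codes over symmetric memoryless channels, IEEE Trans. Inform. Theory
{\bf 55} (2009), 2037--2054.

\bibitem{CT} T. M. Cover and J. A. Thomas, {\it Elements of Information
Theory}, 2nd ed., Wiley, 2006.

\bibitem{CLO} D. Cox, J. Little and D. O'Shea, {\it Ideals, Varieties, and
Algorithms}, 4th ed., Springer, 2015.

\bibitem{Finner} H. Finner, A generalization of H\"older's inequality and
some probability inequalities, Ann. Probab. {\bf 20} (1992), 1893--1901.

\bibitem{GLSS} D. Gavinsky, S. Lovett, M. Saks and S. Srinivasan, A tail
bound for read-$k$ families of functions, Random Structures Algorithms
{\bf 47} (2015), 99--108.

\bibitem{GH} O. Geil and T. H{\o}holdt, Footprints or generalized Bezout's
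theorem, IEEE Trans. Inform. Theory {\bf 46} (2000), 635--641.

\bibitem{HSS} J. H\k{a}z{\l}a, A. Samorodnitsky and O. Sberlo, On codes
decoding a constant fraction of errors on the BSC, Proc. 53rd ACM
Symposium on Theory of Computing (2021).

\bibitem{KLP} T. Kaufman, S. Lovett and E. Porat, Weight distribution and
list-decoding size of Reed-Muller codes, IEEE Trans. Inform. Theory
{\bf 58} (2012), 2689--2696.

\bibitem{KKMPSU} S. Kudekar, S. Kumar, M. Mondelli, H. D. Pfister,
E. \c{S}a\c{s}o\u{g}lu and R. Urbanke, Reed-Muller codes achieve capacity
on erasure channels, IEEE Trans. Inform. Theory {\bf 63} (2017),
4298--4316.

\bibitem{LRV} H. H. L\'opez, C. Renter\'\i a-M\'arquez and
R. H. Villarreal, Affine cartesian codes, Des. Codes Cryptogr. {\bf 71}
(2014), 5--19; arXiv:1202.0085.

\bibitem{Marton} K. Marton, A simple proof of the blowing-up lemma, IEEE
Trans. Inform. Theory {\bf 32} (1986), 445--446.

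\bibitem{NK} L. P. Natarajan and P. Krishnan, Berman codes: a
generalization of Reed-Muller codes that achieve BEC capacity,
arXiv:2202.09981.

\bibitem{NW} Z. Nie and A. Y. Wang, Hilbert functions and the finite
degree Zariski closure in finite field combinatorial geometry, J. Combin.
Theory Ser. A {\bf 134} (2015), 196--220.

\bibitem{PSW} F. Pernice, O. Sprumont and M. Wootters, List-decoding
capacity implies capacity on the $q$-ary symmetric channel,
arXiv:2410.20020.

\bibitem{PSZ} H. D. Pfister, O. Sprumont and G. Z\'emor, From bit to
block: decoding on erasure channels, arXiv:2501.05748.

\bibitem{RP1} G. Reeves and H. D. Pfister, Reed-Muller codes on BMS
channels achieve vanishing bit-error probability for all rates below
capacity, IEEE Trans. Inform. Theory {\bf 70} (2024), 920--949.

\bibitem{RP2} G. Reeves and H. D. Pfister, Achieving capacity on
non-binary channels with generalized Reed-Muller codes, arXiv:2305.07779.

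\bibitem{Sam} A. Samorodnitsky, An upper bound on $\ell_q$ norms of noisy
functions, IEEE Trans. Inform. Theory {\bf 66} (2020), 742--748.

\bibitem{Tal} M. Talagrand, Concentration of measure and isoperimetric
inequalities in product spaces, Publ. Math. Inst. Hautes \'Etudes Sci.
{\bf 81} (1995), 73--205.

\bibitem{TZ} J.-P. Tillich and G. Z\'emor, Discrete isoperimetric
inequalities and the probability of a decoding error, Combin. Probab.
Comput. {\bf 9} (2000), 465--479.

\end{thebibliography}

\end{document}
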